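\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\phy}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\pscal}[2]{\langle #1,#2\rangle}

\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}

\begin{document}

\title{Non-Integrable Analytic Geodesic Flows\\ with Vanishing Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that arbitrarily close to the round metric on the two-sphere, and
to any flat metric on the two-torus, there are real-analytic Riemannian
metrics whose geodesic flow has zero topological entropy and is not
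Liouville integrable. Almost every geodesic is quasiperiodic, while
hyperbolic closed geodesics accumulate on a set of positive measure. For
the sphere we also prove a realization theorem: {\em every} reversible
analytic Reeb flow that is close to the round geodesic flow on a large
enough complex domain is analytically conjugate to the geodesic flow of an
analytic metric.

\vspace*{1ex}
\noindent
Math. Class.: 37J30, 37J35, 37B40, 53D25, 53C28
\end{abstract}

\section{Introduction}

Consider a Riemannian metric $g$ on a closed oriented surface $M$. In local
coordinates $(x,p)$ on $T^*M$ its unit cotangent bundle and the canonical
contact form are
\begin{equation}
  Y=\{g^{-1}(p,p)=1\},\qquad \alpha=p_1\dee x_1+p_2\dee x_2\,.
\end{equation}
The geodesic flow is generated by the Reeb field $R$, which is defined by
$i_R\dee\alpha=0$ and $\alpha(R)=1$. It is reversible, since the involution
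$p\mapsto-p$ changes the sign of $\alpha$. The flow is called Liouville
integrable if it has a $C^1$ first integral $F:Y\to\R$ with $\dee F\neq0$
almost everywhere. For an analytic metric any non-constant analytic first
integral has this property. Along a hyperbolic closed orbit the differential
of a first integral must vanish, because the linearized return map fixes no
non-zero covector.

The topological entropy of the flow is positive exactly when there is a
horseshoe \cite{Katok80}. A non-constant analytic first integral forces the
entropy to vanish. This is due to Paternain \cite{Paternain91}, and it has
recently been extended to all dimensions by Liu, Liu and Zhang \cite{LLZ}.
Our subject is the converse: is an analytic geodesic flow without chaos
necessarily integrable? In genus at least two the entropy is always positive
\cite{Dinaburg71} and there is never an analytic integral \cite{Kozlov79},
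so the question concerns the sphere and the torus.

There is some evidence for a positive answer. Glasmachers and Knieper
\cite{GK} proved that a torus with zero entropy is foliated by minimal
geodesics in every direction, and they asked whether its flow is Liouville
integrable (Problem~3 of that paper). Katok and Krikorian \cite{KK} raise
the corresponding question for twist maps. Non-integrable flows with zero
entropy are known for smooth Finsler metrics \cite{Katok73,Schroeder} and on
nilmanifolds of higher dimension \cite{Butler03}. There are also transitive
and ergodic analytic pseudo-rotations of surfaces \cite{Berger,Delaporte},
but these have no twist and at most two periodic points. For analytic
Riemannian surfaces there are two obstacles. A perturbation cannot be
localized, so that opening one resonance tends to split the separatrices of
all the others. Moreover a metric acts on all geodesics through a point at
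once. We will prove that the answer is nevertheless negative on both
surfaces.

\begin{teo}\label{teo:main}
Let $(M,g_0)$ be the round two-sphere or a flat two-torus. Every $C^\infty$
neighborhood of $g_0$ contains a real-analytic Riemannian metric whose
geodesic flow has the following properties.
\begin{enumerate}
\item The topological entropy is zero, and almost every point of $Y$ lies on
an invariant torus on which the flow is smoothly conjugate to a linear flow.
\item The closure of the union of the hyperbolic closed orbits has positive
Liouville measure.
\item Every $C^1$ first integral has vanishing differential on a set of
positive measure. In particular the flow is not Liouville integrable, and
every analytic first integral is constant.
\end{enumerate}
\end{teo}

The third property follows from the second. On the sphere the curvature is
positive, so by Lewy's theorem \cite{Lewy38} the examples are analytic convex
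surfaces in $\R^3$. Theorem~\ref{teo:main} may be compared with the result of
Corsi and Kaloshin \cite{CK}, who found an analytic non-Liouville metric on
the torus that is integrable on an open part of $Y$. To control the entropy
one has to know the flow on all of $Y$, separatrices included.

We therefore construct the flow first and the metric afterwards. In
sections~\ref{sec:action} and~\ref{sec:entropy} infinitely many pendulum
islands are inserted into an integrable contact form on a complex
neighborhood of $Y$. This uses cutoff functions, but the result is
holomorphic for a deformed complex structure. The idea of obtaining analytic
dynamics by deforming a complex structure is Berger's \cite{Berger}, and
normal forms on complex action domains with holes at the resonances were
studied by Krikorian \cite{Krikorian22}. The surface and its metric are then
recovered from a family of rational curves, in the manner of twistor theory
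\cite{Hitchin82,LM02}; see also \cite{BP}. We explain this step first. On the
sphere it needs the realization theorem of section~\ref{sec:sphere}.

\section{Rational Curves}

From now on $Y$ and $\alpha_0$ belong to the metric $g_0$. Let $M_\C$ be the
complexification of $M$, which is an affine quadric or $\C^2/\Lambda$, and
put
\[
  G=\{(x,p)\in T^*M_\C:\ g_0^{-1}(p,p)=1\}\,.
\]
The form $\alpha_0$ extends to a holomorphic contact form on $G$. We write
$\iota(x,p)=(x,-p)$, and $\kappa$ for complex conjugation, whose fixed set is
$Y$. Each fibre of $G$ is an affine conic. Adding its two points at infinity
gives a $\PP^1$-bundle $Z\to M_\C$. The added points form two sections
$Z_\pm$. They make up the fixed set of $\iota$, they are exchanged by
$\kappa$, and $\alpha_0$ has simple poles along them. The compact part of $Z$
lying over $M$ is denoted by $Z_M$. Closeness always refers to the $C^\infty$
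topology on a fixed compact set.

A smooth complex-valued one-form on an open subset of $G$ invariant under
$\iota$ and $\kappa$ will be called {\em admissible} if
\begin{equation}\label{eq:adm}
  \dee\alpha\wedge\dee\alpha=0,\qquad \iota^*\alpha=-\alpha,\qquad
  \kappa^*\alpha=\bar\alpha\,.
\end{equation}
For holomorphic forms the first equation is automatic.

An admissible form close to $\alpha_0$ determines a complex structure, as in
\cite{Hitchin00}. Indeed $\dee\alpha$ is decomposable by \eqref{eq:adm}, so
$\Theta=\alpha\wedge\dee\alpha$ is a closed decomposable three-form, and
$\Theta\wedge\bar\Theta\neq0$ by closeness. Declare a one-form $\gamma$ to be
of type $(1,0)$ if $\gamma\wedge\Theta=0$. Differentiating gives
$\dee\gamma\wedge\Theta=0$, so $\dee\gamma$ has no $(0,2)$ part. By the
Newlander-Nirenberg theorem we obtain a complex structure $J_\alpha$ close to
the standard one $J_0$. The form $\alpha$ has type $(1,0)$ and $\dee\alpha$
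has type $(2,0)$, hence $\alpha$ is $J_\alpha$-holomorphic. The map $\iota$ is
holomorphic and $\kappa$ is antiholomorphic. On any open set where $\alpha$
was holomorphic to begin with, $J_\alpha=J_0$.

Such a form comes from a Riemannian metric as soon as it can be continued to
infinity with simple poles.

\begin{lem}\label{lem:twistor}
Let $J$ be a complex structure on a fixed invariant neighborhood of $Z_M$ for
which $\iota$ is holomorphic and $\kappa$ is antiholomorphic. Let $\alpha$ be
a one-form that is $J$-holomorphic apart from at most simple poles along
$Z_\pm$, with $\iota^*\alpha=-\alpha$ and $\kappa^*\alpha=\bar\alpha$. If $J$
is close enough to $J_0$ and $\alpha|_Y$ to $\alpha_0|_Y$, then $(Y,\alpha)$
is isomorphic to the unit cotangent bundle of a real-analytic metric on $M$
with its canonical form. This metric can be taken as close to $g_0$ as we
wish by improving the closeness of the data. The isomorphism is analytic for
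the structure that $J$ induces on $Y$.
\end{lem}

\proof Along a fibre of $Z$ the linearized Cauchy-Riemann operator is
$\bar\partial$ on $\mathcal O(2)\oplus\mathcal O\oplus\mathcal O$. It is
surjective, and its kernel consists of reparametrizations and constant normal
fields. By the implicit function theorem (see e.g.\ \cite{MS}) each point of
$Z_+$ near $Z_M$ lies on a unique $J$-holomorphic sphere close to the fibre.
These spheres form a smooth foliation close to the original one, and a
holomorphic normal field of a leaf is determined by its value on $Z_+$.

Let $\Pi$ be the projection to $Z_+$ along the leaves. As a component of the
fixed set of $\iota$, $Z_+$ is a complex submanifold. The variation of a leaf
in the direction $v\in TZ_+$ is the holomorphic normal field with value $v$.
It depends complex linearly on $v$, so $\Pi$ is holomorphic. By uniqueness
$\iota$ preserves each leaf and $\kappa$ permutes the leaves. Thus $\kappa$
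induces an antiholomorphic involution of $Z_+$, whose fixed set $\Sigma$ is a
real-analytic surface close to $M$. The map $\Pi|_Y$ is a submersion onto
$\Sigma$.

A leaf $C$ over $\Sigma$ meets each of $Z_\pm$ once, transversally. Choose a
coordinate $\mu$ on $C$ in which these points are $0$ and $\infty$ and
$C\cap Y=\{|\mu|=1\}$. Then $\iota(\mu)=-\mu$. The restriction of $\alpha$ to
$C$ has at most simple poles, so it is a multiple of $\dee\mu/\mu$. This form
is even under $\iota$ while $\alpha$ is odd, and therefore the restriction
vanishes.

It follows that for $v\in T_{\Pi(C)}\Sigma$ the value of $\alpha$ on a lift
of $v$ is a well-defined meromorphic function on $C$. It is odd, has at most
simple poles at $0$ and $\infty$, and is real on the unit circle. Hence at
$\mu=e^{\imag t}$ we have on $TY$
\[
  \alpha=(\cos t\;\omega_1+\sin t\;\omega_2)\circ\dee\Pi,\qquad
  \omega_1,\omega_2\in T^*_{\Pi(C)}\Sigma\,.
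\]
The covector in brackets defines an analytic map $\Phi:Y\to T^*\Sigma$ that
pulls the canonical form back to $\alpha$. Since $\alpha$ is a contact form
$\Phi$ is an immersion, so $\omega_1$ and $\omega_2$ are independent. Thus
$\Phi$ is a diffeomorphism onto the unit cotangent bundle of
$g=\omega_1^2+\omega_2^2$. This metric is analytic, because $g^{-1}$ is
determined by being equal to $1$ on the images of three suitable local
analytic sections of $Y\to\Sigma$. It is close to $g_0$ because $\Pi|_Y$ and
$\alpha|_Y$ are close to the original ones. Finally, the smooth
identification of $\Sigma$ with $M$ can be approximated by an analytic one
\cite{Grauert58}. \qed

\section{Action Curve}\label{sec:action}

On both surfaces we start from a form $\pscal{P(z)}{\dee\phy}$, where
$\phy\in\C^2/\Lambda$ are angles and $z\mapsto P(z)$ is the curve of actions.
All modifications take place over the disc $\D=\{|z-\frac12|<\frac14\}$ and
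its mirror image under $\iota$. In the next two paragraphs $f=(f_1,f_2)$ is
holomorphic on the Riemann sphere outside finitely many closed discs in $\D$,
and real for real $z$.

For the torus we take $\phy=x$ and the rational parameter $z\in\PP^1$ of the
conic. Then $\iota$ is $z\mapsto-1/z$ and $Z_\pm=\{z=\pm\imag\}$. We put
\begin{equation}
  P_*(z)=\frac{(1-z^2,\,2z)}{1+z^2},\qquad \E f(z)=f(z)-f(-1/z)\,.
\end{equation}

For the sphere $G=SO(3,\C)$, the columns of a matrix being position, velocity
and their cross product. Let $z$ be the last diagonal entry, and let
$\phy_1,\phy_2\in\C/2\pi\Z$ be the Euler angles of right and left rotation
about the third axis. The left-invariant form
$\alpha_0=\dee\phy_1+z\,\dee\phy_2$ is odd under $\iota$, the right-invariant
form $\dee\phy_2+z\,\dee\phy_1$ is even, and $z\circ\iota=-z$. Expressing
$\pscal{P}{\dee\phy}$ through these two forms shows that it is odd, and
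holomorphic across $z=\pm1$, when $P_1$ is even, $P_2$ is odd and
$P_1(1)=P_2(1)$. With a small $\delta>0$ we put
\begin{equation}
\begin{aligned}
  P_*(z)&=(1+\delta(1-z^2),\,z),\\
  \E f(z)&=(f_1(z)+f_1(-z)+k,\;f_2(z)-f_2(-z)),
\end{aligned}
\end{equation}
where the constant $k$ makes the two components agree at $z=1$.

In both cases $\alpha_*=\pscal{P_*}{\dee\phy}$ is as close to $\alpha_0$ as
we wish, and the twist condition $\det(P_*',P_*'')\neq0$ holds on $\D\cap\R$.
The curve $P=P_*+\E f$ defines an admissible holomorphic form away from the
singularities of $f$ and their mirror images, and $\E f-f$ is holomorphic on
$\D$. We fix an invariant compact neighborhood $K$ of $Y$ in $G$, and
$\sigma$ such that $|\Im\phy|<\sigma$ on the part of $K$ over $\D$.

Suppose that finitely many discs $D_j=\{|z-z_j|<10r_j\}$ with real centers
and disjoint closures in $\D$ are given. To each of them attach a primitive
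vector $e_j\in\Lambda$, a number $\beta_j>0$, a positive integer $N_j$ and a
real amplitude $\eps_j$. Choose integral coordinates $(s_j,n_j)$ modulo $1$
on $\C^2/\Lambda$ with $\partial/\partial s_j=e_j$, and let
$V_j=\cos2\pi N_jn_j$. An island over $D_j$ changes the actions outside $D_j$
as well, so we look for a curve
\begin{equation}\label{eq:P}
  P=P_*+\E\Big(\sum_j f_j\,\dee n_j\Big)\,.
\end{equation}
From here on $f=(f_j)$ denotes the family of scalar unknowns. Each $f_j$ lies
in the real Banach space of bounded holomorphic functions on
$\{|z-z_j|>2r_j\}$ that are real for real $z$.

We now work over one disc and drop the index from $r,\beta,\eps,s,n,V$. Write
\[
  \pscal{P}{\dee\phy}=B(z)\,\dee s+A(z)\,\dee n\,.
\]
Since the singular term in \eqref{eq:P} is a multiple of $\dee n$, the
function $B$ is holomorphic on all of $D_j$. We require that
\begin{equation}\label{eq:open}
  B=b-\beta y^2,\qquad \sup_{D_j}|y-(z-z_j)|<\frac r{10},\qquad
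  \sup_{|\Im\phy|\le\sigma}|\eps V|<\frac{r^2}{100}
\end{equation}
for a real constant $b$ and a holomorphic function $y(z)$. These are open
conditions, and $b$ and $y$ depend analytically on $f$: the number $b$ is the
value of $B$ at its non-degenerate critical point $z_*$ near $z_j$, and
$y/(z-z_*)$ is a square root of $(b-B)/\beta(z-z_*)^2$. By Rouch\'e's theorem
$y$ is a coordinate on $\{|y|<9r\}$, so we may regard $A$ as a function of
$y$ for $3r<|y|<9r$.

The action of the pendulum $y^2+\eps V(n)$ on the level $u^2$ is
\[
  I(u)=\int_0^1u\sqrt{1-\eps V(n)/u^2}\;\dee n\,.
\]
For $|u|>r/2$ it is holomorphic, odd and non-zero, and $I(u)/u\to1$ at
infinity. We want the singular part of $A$ to be a regular multiple of this
universal function, much as in the semi-global theory of singular fibres
\cite{DMT94,Ngoc03}. Define
\begin{equation}\label{eq:T}
\begin{aligned}
  c(u^2)&=\frac1{2\pi\imag}\oint_{|y|=8r}
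     \frac{A(y)-A(-y)}{2I(y)}\,\frac{\dee y}{y-u},\qquad |u|<8r,\\
  T_j(f,\eps_j)(z)&=\frac1{2\pi\imag}\oint_{|z'-z_j|=r}
     \frac{c(y(z')^2)\,I(y(z'))}{z-z'}\,\dee z'\,.
\end{aligned}
\end{equation}
The first integral is the regular Laurent part of an even function, which
justifies the notation. The contours lie inside the domains of the
integrands, and the second integral is holomorphic for $|z-z_j|>r$. Hence
$T_j$ is an analytic map from the open set \eqref{eq:open} into the Banach
space of $f_j$. When $\eps_j=0$ we have $I(u)=u$, so that
\begin{equation}\label{eq:T0}
  T_j(f,0)=0\quad\text{for all } f\,.
\end{equation}

\begin{lem}\label{lem:period}
If $f_j=T_j(f,\eps_j)$, then
\begin{equation}\label{eq:A}
  A=a(y^2)+c(y^2)\,I(y),\qquad 3r<|y|<8r,
\end{equation}
where $a(y^2)$ and $c(y^2)$ are holomorphic for $|y|<8r$ and real for real
$y$.
\end{lem}

\proof Both $A-f_j$ and $cI-T_j$ extend holomorphically across the center of
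the disc. Thus $Q=A-cI$ is holomorphic for $|y|<8r$. Let $Q_1$ be its odd
part. By the definition of $c$, the quotient $Q_1/I$ is the negative Laurent
part of an even function. It extends to $|y|>3r$ and is $O(y^{-2})$. So $Q_1$
is entire and $O(y^{-1})$, which gives $Q_1=0$. \qed

\vspace{1ex}

Equation \eqref{eq:A} is the only obstruction to inserting an island.
Everything else can be done with a cutoff. Let $\chi$ be a smooth function of
$|z-z_j|$ with values in $[0,1]$, equal to $1$ for $|z-z_j|\le5r$ and to $0$
for $|z-z_j|\ge6r$.

\begin{lem}\label{lem:form}
Suppose that $f_j=T_j(f,\eps_j)$ for all $j$. Then there is an admissible
form $\alpha$ near $K$ with the following properties.
\begin{enumerate}
\item It equals $\pscal{P}{\dee\phy}$ outside the discs $|z-z_j|\le6r_j$ and
their mirror images, and also over $D_j$ if $\eps_j=0$.
\item Over $D_j$ it is $\B\,\dee s+\alpha'$, where $\alpha'$ involves only
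$z$ and $n$, and
\begin{equation}\label{eq:B}
  \B=B(z)-\beta\eps\chi(z)V(n)\,.
\end{equation}
\item It depends continuously on the solution and the amplitudes, in
$C^\infty(K)$.
\end{enumerate}
\end{lem}

\proof Let $h=y^2+\eps\chi V$. For $|z-z_j|<5r$ we take the holomorphic form
\begin{equation}\label{eq:inner}
  \alpha=(b-\beta h)\,\dee s+\big(a(h)+c(h)y\big)\,\dee n\,.
\end{equation}
For $4r<|z-z_j|<7r$ let $u$ be the square root of $h$ close to $y$. The
function
\[
  S(u,n)=c(u^2)\int_0^n\Big(u\sqrt{1-\eps V(n')/u^2}-I(u)\Big)\dee n'
\]
is holomorphic in its two arguments and periodic in $n$. On this annulus we
take
\begin{equation}\label{eq:collar}
  \alpha=(b-\beta u^2)\,\dee s+\big(a(u^2)+c(u^2)I(u)\big)\,\dee n
     +\dee(\chi S)-\chi\,\partial_uS\,\dee u\,.
\end{equation}
Where $\chi=1$ the last two terms add up to $c(h)(y-I(u))\,\dee n$, so
\eqref{eq:collar} agrees with \eqref{eq:inner}. Where $\chi=0$ we have $u=y$,
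and it agrees with $\pscal{P}{\dee\phy}$ by Lemma~\ref{lem:period}. The
function $u$ is only smooth, but every term in the differential of
\eqref{eq:collar} contains the factor $\dee u$. Hence
$\dee\alpha\wedge\dee\alpha=0$. The formulas are compatible with $\kappa$,
and over the mirror discs we define the form by $\iota^*\alpha=-\alpha$. For
$\eps=0$ we have $u=y$ and $S=0$. The three properties can now be read
off. \qed

\section{Vanishing Entropy}\label{sec:entropy}

We add the islands one at a time, starting from $\alpha_*$. Assume that we
have $m$ discs, positive amplitudes, and a solution of $f=T(f,\eps)$ at which
$\id-\partial_fT$ is invertible. Assume also that the form $\alpha^{(m)}$ of
Lemma~\ref{lem:form} is close to $\alpha_*$.

Remove the closed discs from $[\frac38,\frac58]$ and take a longest remaining
interval. On it $P$ is $C^2$ close to $P_*$, so by the twist condition the
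direction of $P'$ varies strictly monotonically. Therefore its middle third
contains a point $z_{m+1}$ at which
\[
  \pscal{P'}{e_{m+1}}=0,\qquad \pscal{P''}{e_{m+1}}=-2\beta_{m+1}<0
\]
for some primitive $e_{m+1}\in\Lambda$ with $|e_{m+1}|>m$. At this point
$B'=0$, $B''<0$ and $A'\neq0$. Choose $r_{m+1}<2^{-m-1}/100$ so small that
the closure of $D_{m+1}$ is disjoint from the earlier ones, that $B''<0$ and
$A'\neq0$ on its real diameter, and that the condition on $y$ in
\eqref{eq:open} holds. The integer $N_{m+1}$ is arbitrary.

By \eqref{eq:T0} the old solution together with $f_{m+1}=0$ solves the
enlarged system for $\eps_{m+1}=0$. The derivative of $f-T$ there is block
triangular, and its diagonal blocks are the old derivative and the identity.
The implicit function theorem gives a solution, again with invertible
derivative, for all small $\eps_{m+1}>0$. By Lemma~\ref{lem:form} the
resulting form $\alpha^{(m+1)}$ tends to $\alpha^{(m)}$ in $C^\infty(K)$ as
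$\eps_{m+1}\to0$.

If the amplitudes decrease fast enough, the forms converge in $C^\infty(K)$
to an admissible form $\alpha$, as close to $\alpha_*$ as we wish. Over each
$D_j$ it has the second property of Lemma~\ref{lem:form}. On the real part
over $D_j$ write $\dee\alpha'=w\,\dee z\wedge\dee n$. The conditions
\begin{equation}\label{eq:keep}
  w\neq0,\qquad \partial_z^2\B<0,\qquad
  B'(z_*)=0\ \text{ for some real $z_*$ with } |z_*-z_j|<r_j
\end{equation}
hold when the $j$-th island is created, and they are open. We take the later
amplitudes so small that they hold in the limit, for every $j$.

\begin{lem}\label{lem:flow}
The Reeb flow of $\alpha|_Y$ has properties 1 and 2 of
Theorem~\ref{teo:main}.
\end{lem}

\proof Let $z$ be real and outside all the $D_j$ and their mirror images.
Near this level every $\alpha^{(m)}$ has the form $\pscal{P}{\dee\phy}$, so
on the level its Reeb field is a constant combination of the
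$\partial/\partial\phy_i$. The same is then true for $\alpha$. The level is
an invariant torus with a linear flow, or a closed orbit when $M$ is the
sphere and $z=\pm1$.

Over $D_j$ we have
$\dee\alpha=w\,\dee z\wedge\dee n+\dee\B\wedge\dee s$, and the Reeb field is
a multiple of
\[
  \frac{\partial}{\partial s}+\frac1w\Big(\partial_n\B\,
  \frac{\partial}{\partial z}-\partial_z\B\,\frac{\partial}{\partial n}\Big)\,.
\]
It preserves $\B$ and commutes with $\partial/\partial s$. By \eqref{eq:B}
and \eqref{eq:keep} the critical points of $\B(z,n)$ are given by $z=z_*$ and
$V'=0$. They are $N_j$ non-degenerate maxima and $N_j$ non-degenerate
saddles. Each gives a closed orbit parallel to $e_j$, and the saddles give
hyperbolic ones. The other orbits on the level of the saddles are asymptotic
to these. Near the boundary $\B$ depends only on $z$, so every component of a
regular level is a torus. It carries two independent commuting vector fields,
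and hence the flow on it is linear in suitable coordinates.

Thus every ergodic invariant measure is carried by a closed orbit or by a
linear flow on a torus. By the variational principle the topological entropy
is zero. The points not on such tori lie on countably many curves and
surfaces. This is property~1.

The set $E=[\frac38,\frac58]\setminus\bigcup D_j$ has measure at least
$\frac14-20\sum r_j>0$. At each step a longest interval was cut into pieces
of at most two thirds of its length. So the lengths tend to zero, and every
point of $E$ is a limit of centers $z_j$ with $j\to\infty$. A closed line
parallel to $e_j$ is $O(1/|e_j|)$-dense in the real torus of angles, and
$|e_j|\to\infty$. Hence the hyperbolic orbits accumulate at every point of
$\{z\in E\}$, which is property~2. \qed

\vspace{1ex}

For the torus let $K$ consist of the points with $|\Im\phy|\le1$ and $z$
outside small neighborhoods of $\pm\imag$. Outside $\D$ and its mirror image
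$\alpha=\pscal{P}{\dee\phy}$, and by the maximum principle the limit $P-P_*$
is holomorphic there, also at $z=\pm\imag$. So $J_\alpha$ extends by $J_0$
across $Z_\pm$, where $\alpha$ has simple poles. Lemmas~\ref{lem:twistor}
and~\ref{lem:flow} now prove Theorem~\ref{teo:main} for the torus.

Note that $N_j$ was chosen after $e_j$, and that the $N_j$ hyperbolic orbits
have length $O(|e_j|)$. Along a sequence of lengths, the number of hyperbolic
closed geodesics can therefore be made to exceed any given function, although
the entropy vanishes.

\section{Round Sphere}\label{sec:sphere}

On the sphere the closure of every complex level of $z$ meets $Z_\pm$ over
the poles, so the islands cannot be kept away from infinity. Here, however,
the continuation to infinity is possible for any form. The following
flexibility statement is in the spirit of Guillemin's construction of Zoll
metrics \cite{Guillemin76}. Applied to the form of Lemma~\ref{lem:flow} it
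completes the proof of Theorem~\ref{teo:main}.

\begin{teo}\label{teo:sphere}
There is a compact neighborhood $K$ of $Y$ in $SO(3,\C)$ with the following
property. If $\alpha$ is admissible and close enough to $\alpha_0$ on $K$,
then $(Y,\alpha)$ is isomorphic to the unit cotangent bundle of a
real-analytic metric on $S^2$, which tends to $g_0$ as $\alpha\to\alpha_0$.
If $\alpha$ is holomorphic, the isomorphism is real-analytic.
\end{teo}

We first introduce coordinates. Write
$M_\C=\{(\zeta,\eta)\in\PP^1\times\PP^1:\zeta\neq\eta\}$, with
$g_0=4\,\dee\zeta\,\dee\eta/(\zeta-\eta)^2$ and $M=\{\eta=-1/\bar\zeta\}$.
The geodesics
\[
  \zeta=m+\xi^{-1}\tan(\tau/2),\qquad \eta=m-\xi^{-1}\cot(\tau/2)
\]
with arclength $\tau$ give a chart $(m,\xi,\tau)$ of $G$ on
$U_1=\C\times\C^*\times\{|\tau|<1\}$, in which
\begin{equation}
  \alpha_0=\dee\tau+\xi\,\dee m,\qquad \iota(m,\xi,\tau)=(m,-\xi,-\tau)\,.
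\end{equation}
Near $Z_+\cap Z_M$, away from $\zeta=\infty$, the functions
$(m,1/\xi,\xi\tau)$ are coordinates on $Z$. The isometry
$(\zeta,\eta)\mapsto(1/\zeta,1/\eta)$ gives a second chart $(m',\xi',\tau')$
on a domain $U_2$. Put $\tilde m=1/m'$ and $\tilde\xi=-m'^2\xi'$, so that
$\alpha_0=\dee\tau'+\tilde\xi\,\dee\tilde m$. With $q=1/(m\xi)$ the change of
coordinates is
\begin{equation}\label{eq:change}
  \tilde m=m(1+q^2),\qquad \tilde\xi=\frac{\xi}{1+q^2},\qquad
  \tau'=\tau-2\arctan q\,.
\end{equation}

Call a holomorphic map {\em special} if it preserves $\alpha_0$ and commutes
with $\iota$. It then preserves $\partial/\partial\tau$, so it has the form
$\Psi=\id+(\psi_1,\psi_2,\psi_3)$ with functions $\psi_i(m,\xi)$ that satisfy
\begin{equation}\label{eq:special}
  \dee(\psi_3+\xi\psi_1)=\psi_1\,\dee\xi-\psi_2\,\dee m-\psi_2\,\dee\psi_1\,.
\end{equation}
We need a splitting lemma of Cartan type for these maps; compare
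\cite{Forstneric03}. All discs and annuli are centered at the origin.

\begin{lem}\label{lem:split}
Let $\Psi$ be special and uniformly close to the identity over a product of
annuli, and let $v$ be one of the variables $m,\xi$. Over any slightly
smaller product, $\Psi=\Psi^+\circ\Psi^-$ with special maps close to the
identity. The map $\Psi^+$ extends to the inside of the annulus in $v$. The
map $\Psi^-$ extends to the outside, with $\Psi^--\id=O(1/v)$.

When $v=\xi$, the variable $m$ may instead range over the exterior of a disc,
provided that $\Psi-\id=O(1/m)$. Both factors then inherit this property.
\end{lem}

\proof A holomorphic function $H(m,\xi)$ that is odd in $\xi$ generates a
flow of special maps, with vector field
$X_H=(\partial_\xi H,-\partial_mH,H-\xi\partial_\xi H)$. Suppose that
$|\Psi-\id|\le\epsilon$ and take $H=\psi_3+\xi\psi_1$. By \eqref{eq:special}
and Cauchy's estimates, $\Psi-\id=X_H+O(\epsilon^2/\rho)$ after shrinking the
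domain by $\rho$. Split $H=H^++H^-$ into non-negative and negative powers of
$v$. Both parts are odd in $\xi$ and of size $O(\epsilon/\rho)$ on their
extended domains, and they are $O(1/m)$ if $H$ is. The special map
\[
  \Psi_1=\exp(-X_{H^+})\circ\Psi\circ\exp(-X_{H^-})
\]
then satisfies $|\Psi_1-\id|\le C\rho^{-k}\epsilon^2$ on the domain shrunk by
a fixed multiple of $\rho$, with constants $C$ and $k$ independent of $\rho$
and $\epsilon$. Repeat this with $\rho/2,\rho/4,\dots$. For small $\epsilon$
the errors decrease quadratically. The products of the left factors and of
the right factors converge uniformly on their extended domains, and the
limits are $\Psi^+$ and $\Psi^-$. \qed

\proof[Proof of Theorem~\ref{teo:sphere}] The first step is to find, on any
given compact subset of $U_i$, a smooth map $F_i$ close to the identity that
commutes with $\iota$ and satisfies $F_i^*\alpha=\alpha_0$. We use Hamilton's
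theorem \cite{Hamilton77}: on the closure of a smoothly bounded strictly
pseudoconvex domain in $\C^3$, an integrable complex structure close to the
standard one has holomorphic coordinates close to the standard ones. Such
domains exhaust $U_i$. Apply the theorem to $J_\alpha$, and keep the even
part of the first coordinate and the odd parts of the other two. In these
coordinates $\iota$ is unchanged, and $\alpha$ is holomorphic and close to
$\alpha_0$.

Now let $\gamma=\alpha-\alpha_0$ and $\alpha_t=\alpha_0+t\gamma$. The Reeb
field $R_t$ is close to $\partial/\partial\tau$, so we can solve
$R_th_t=-\gamma(R_t)$ with $h_t=0$ on $\{\tau=0\}$. The vector field defined
by $\alpha_t(X_t)=h_t$ and $i_{X_t}\dee\alpha_t=-\gamma-\dee h_t$ is
invariant under $\iota$. Its flow pulls $\alpha_t$ back to $\alpha_0$, and
this gives $F_i$.

The second step is to make the two charts compatible up to infinity. Fix a
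large constant $L$. The map $F_1^{-1}F_2$ preserves $\alpha_0$ and hence
$J_0$, so it is special. It is close to the identity over
$\frac1{20}\le|m|\le20$, $\frac L{20}\le|\xi|\le200L$. Lemma~\ref{lem:split}
with $v=m$ gives
\[
  F_1^{-1}F_2=\Psi_1\circ\Psi,
\]
where $\Psi_1$ is defined for $|m|\le10$ and $\Psi$ for $|m|\ge\frac1{10}$,
both for $\frac L{10}\le|\xi|\le100L$. The change of coordinates
\eqref{eq:change} is $\id+O(1/m)$. So in the coordinates
$(\tilde m,\tilde\xi,\tau')$ the map $\Psi$ is still close to the identity
and of the form $\id+O(1/\tilde m)$. Lemma~\ref{lem:split}, applied to
$\Psi^{-1}$ with $v=\tilde\xi$, gives $\Psi=\Gamma\circ\Psi_2^{-1}$ for
$|\tilde m|\ge\frac14$. Here $\Psi_2$ is defined for $|\tilde\xi|\le50L$ and
$\Gamma$ for $|\tilde\xi|\ge L/2$. Altogether
\begin{equation}\label{eq:cocycle}
  F_2\Psi_2=F_1\Psi_1\,\Gamma\,.
\end{equation}

Since $\Psi_2-\id=O(1/\tilde m)$, equation \eqref{eq:special} shows that its
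second component is $O(1/\tilde m^2)$. In the coordinates $m'=1/\tilde m$,
$\xi'=-\tilde m^2\tilde\xi$ the map $\Psi_2$ therefore extends across $m'=0$,
to the set $|m'|\le4$, $|\xi'|\le3L$. Since $\Gamma-\id=O(1/\tilde\xi)$, the
map $\Gamma$ extends across $Z_+$ in the coordinates
$(\tilde m,1/\tilde\xi,\tilde\xi\tau')$, and it preserves $Z_+$. By the
maximum principle both extensions are close to the identity.

The last step is the gluing. In a thin neighborhood of $Z_M$ consider the
caps
\[
  C_1=\{|m|<2,\ L<|\xi|\le\infty\},\qquad
  C_2=\{|m'|<2,\ L<|\xi'|\le\infty\},
\]
which cover $Z_+$. Let $C_0$ be the complement of the smaller closed caps
$\{|m|\le\frac32,\ |\xi|\ge2L\}$ and $\{|m'|\le\frac32,\ |\xi'|\ge2L\}$ and
of their images under $\kappa$. It is relatively compact in $G$. We take $K$
so large that it contains $C_0$ and all the domains used above.

Equip $C_0$ with $(J_\alpha,\alpha)$ and the caps with $(J_0,\alpha_0)$.
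Attach $C_i$ to $C_0$ by $F_i\Psi_i$, attach $C_2$ to $C_1$ by $\Gamma$, and
attach $\kappa C_1$ and $\kappa C_2$ by the conjugate maps. These maps
preserve the forms and the complex structures, and \eqref{eq:cocycle} is the
cocycle condition. They are close to the identity and compatible with $\iota$
and $\kappa$. After the pieces are shrunk slightly, an invariant partition of
unity therefore identifies the glued manifold with a neighborhood of $Z_M$.
The identification is equivariant, close to the identity on each piece, and
equal to the identity near $Y$.

We obtain a complex structure close to $J_0$, and an extension of $\alpha$
from a neighborhood of $Y$ that is holomorphic apart from simple poles along
$Z_\pm$. Lemma~\ref{lem:twistor} gives the metric. If $\alpha$ is holomorphic
then $J_\alpha=J_0$ near $Y$, so the isomorphism is analytic in the usual
sense. \qed

\vspace{2ex}

\noindent\emph{Remark.} Our examples do have non-constant smooth first
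integrals, namely suitable functions of $\B$ supported in a single chain of
islands. We do not know whether an analytic geodesic flow on a surface can
have zero entropy and no non-constant $C^1$ first integral at all.

\end{document}
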